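\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Center foliations: absolute continuity forces regularity and is $C^r$-exceptional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the disintegration of volume along the center foliation of a volume preserving, dynamically coherent, partially hyperbolic diffeomorphism with one-dimensional center, on an arbitrary closed manifold. For accessible systems we characterize absolute continuity. It holds exactly when the center-stable foliation, the center-unstable foliation, or both, according to the sign of the center exponent, have holonomies with continuous Jacobian. We deduce that, for every $2\le r\le\infty$, the center foliation is singular on a $C^r$-open and dense set of plaque expansive systems. The regularity statement is also proved for compact center leaves of any dimension, under center bunching.
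\end{abstract}

\section{Introduction and statements}

The strong foliations of a $C^2$ partially hyperbolic diffeomorphism are always absolutely continuous, but the center foliation need not be. We consider volume preserving systems and the two questions that organize Var\~ao's paper \cite{Va}:

\begin{itemize}
\item absolute continuity: for which systems does it hold, and is its failure typical?
\item rigidity: what additional regularity does it force?
\end{itemize}

Shub and Wilkinson \cite{SW} found open sets where absolute continuity fails (see also \cite{RW}). It has since been expected that failure is the typical behavior; see \cite{HP,Go}. The criteria of Hirayama and Pesin \cite{HP} and of Saghin and Xia \cite{SX} compare Lyapunov exponents with the growth of the leaves. To apply them one has to move the exponents, and the general tool for this \cite{BB} works in the $C^1$ topology only. Precise answers to the two questions are known in special families.

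\begin{itemize}
\item \textit{Circle leaves and perturbed time-one maps of geodesic flows.} Avila, Viana and Wilkinson \cite{AVW1,AVW2} proved a dichotomy between atomic disintegration and rigidity. Related results for skew products are in \cite{VY1}.
\item \textit{Anosov diffeomorphisms of $\mathbb T^3$.} Gogolev \cite{Go} characterized absolute continuity by periodic data. Var\~ao \cite{Va} showed that it does not imply smooth conjugacy to the linear model, and that singular non-atomic disintegrations occur. For derived from Anosov systems see also \cite{PTV,VY2}.
\end{itemize}

These arguments use the global structure of the family. Our results require no model. The manifold and the dimensions of $E^s$ and $E^u$ are arbitrary, and the center leaves may be non-compact and may grow exponentially under iteration.

We say that the center-stable foliation $\F^{cs}$ \textit{has continuous Jacobian} if all its holonomies between unstable leaves are absolutely continuous, with positive Jacobians that depend continuously on the point and on the leaves. The definition for $\F^{cu}$ is symmetric. The center foliation $\F^c$ is \textit{singular} if some set of full volume meets every center leaf in a set of zero leaf volume. Other definitions are in \S\ref{sec.prelim}.

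\begin{theo}\label{theo.criterion}
Let $f$ be a $C^2$ volume preserving, accessible, dynamically coherent, partially hyperbolic diffeomorphism with one-dimensional center, and let $\lambda^c$ be its center Lyapunov exponent. Then $\F^c$ is either absolutely continuous or singular. It is absolutely continuous if and only if one of the following holds:
\begin{itemize}
\item[i)] $\lambda^c>0$ and $\F^{cs}$ has continuous Jacobian;
\item[ii)] $\lambda^c<0$ and $\F^{cu}$ has continuous Jacobian;
\item[iii)] $\lambda^c=0$ and both foliations have continuous Jacobian.
\end{itemize}
In these cases the conditional measures are equivalent to arc length.
\end{theo}

Thus a hypothesis on almost every leaf gives regularity at every point. A codimension one foliation with continuous Jacobian is $C^1$. Hence, in dimension three, absolute continuity of $\F^c$ forces one of $\F^{cs}$, $\F^{cu}$ to be a $C^1$ foliation. By the examples of \cite{Va}, it does not force smooth conjugacy to an algebraic model.

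This regularity can be destroyed by perturbations that are small in any $C^r$ topology. This confirms the expected typical behavior for one-dimensional center, under the standard hypothesis that makes the center foliation persist.

\begin{theo}\label{theo.generic}
Let $2\le r\le\infty$. Let $f_0$ be a $C^r$ volume preserving, dynamically coherent, partially hyperbolic diffeomorphism whose center foliation is one-dimensional and plaque expansive. There is a $C^1$-neighborhood $\mathcal U$ of $f_0$ in $\mathrm{Diff}^r_m(M)$ such that the center foliation is singular for every diffeomorphism in a $C^r$-open and $C^r$-dense subset of $\mathcal U$.
\end{theo}

The proof does not need to change the center exponent. For compact leaves, the method of Theorem \ref{theo.criterion} works in every center dimension, with no assumption on the exponents.

\begin{theo}\label{theo.compact}
Let $f$ be a $C^2$ volume preserving, accessible, center bunched, dynamically coherent, partially hyperbolic diffeomorphism whose center leaves are the fibers of a fiber bundle. If $\F^c$ is not singular, then $\F^{cs}$ and $\F^{cu}$ have continuous Jacobian, and the conditional measures on center leaves are given by a positive continuous density on $M$. If moreover $\dim E^s=\dim E^u=1$, then $\F^c$ is a $C^1$ foliation.
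\end{theo}

We do not treat non-compact center leaves of dimension greater than one.

Several ingredients have precedents. Invariance of center disintegrations under strong holonomies is the subject of the invariance principle \cite{Le,AV}. Its relation with the invariance of unstable measures under center holonomies appears in \cite{AVW1,TY,CP}. Those results assume compact or quasi-isometric center leaves; here absolute continuity takes the place of that assumption. The sums in \S\ref{sec.generic} are analogues of the periodic cycle functionals of \cite{KK}.

\medskip
\textit{Organization of the paper.} In \S\ref{sec.prelim} we fix notation and state the results that we quote. In \S\ref{sec.invariance} we show that absolutely continuous conditional measures are invariant under one of the strong holonomies. In \S\ref{sec.rigidity} we pass from almost every point to every point and prove Theorem \ref{theo.criterion}. Theorem \ref{theo.generic} is proved in \S\ref{sec.generic} and Theorem \ref{theo.compact} in \S\ref{sec.compact}.

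\section{Preliminaries}\label{sec.prelim}

\subsection{Partially hyperbolic diffeomorphisms}

Let $M$ be a closed connected manifold with a smooth probability volume $m$. A diffeomorphism $f$ is \textit{partially hyperbolic} if there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles and a metric such that, for unit vectors $v^*\in E^*_x$,
$$\|Dfv^s\|<\|Dfv^c\|<\|Dfv^u\|,\qquad \|Dfv^s\|<1<\|Dfv^u\|.$$
It is \textit{center bunched} if, at every point, both $\|Df|E^s\|$ and $\|(Df|E^u)^{-1}\|$ are smaller than $(\|Df|E^c\|\,\|(Df|E^c)^{-1}\|)^{-1}$. This is automatic when $\dim E^c=1$.

The strong foliations are $\F^s$ and $\F^u$. The map is \textit{accessible} if any two points are joined by a path made of finitely many arcs in strong leaves. It is \textit{dynamically coherent} if there are invariant foliations $\F^{cs}$, $\F^{cu}$ tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$; their intersection is $\F^c$. We write $J^*$ for the Jacobian of $f$ along $E^*$. Local leaves $\F^*_\loc(x)$ have a fixed small radius $r_0$.

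We use the following facts, and their symmetric versions, for $f$ of class $C^2$, volume preserving, center bunched and dynamically coherent.

\begin{itemize}
\item[(F1)] If $f$ is accessible, it is ergodic \cite{BW}.
\item[(F2)] Strong holonomies between transversals are absolutely continuous. Their Jacobians are positive and depend continuously on the point and on the transversals. The conditional measures of $m$ on unstable plaques are normalized restrictions of the measures
$$d\nu^u_x(x')=\prod_{n\ge1}\frac{J^u(f^{-n}x)}{J^u(f^{-n}x')}\;d\vol_{\F^u(x)}(x').$$
The bundles $E^*$ are H\"older continuous, uniformly on $C^2$-bounded sets of maps that are $C^1$-close to $f$. See \cite{BP,HPS}.
\item[(F3)] Inside center-unstable leaves $\F^u$ is a uniformly $C^1$ foliation \cite{PSW1,Br}. Its holonomies between center plaques have continuously varying derivative, and they converge to the identity in the $C^1$ sense as the unstable distance tends to zero.
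\end{itemize}

For Theorem \ref{theo.generic} we also need the following. Here $\dim E^c=1$, and all maps are volume preserving and $C^r$, $2\le r\le\infty$.

\begin{itemize}
\item[(F4)] If $f_0$ is dynamically coherent and plaque expansive in the sense of \cite{HPS}, then every $g$ in a $C^1$-neighborhood $\mathcal U$ is dynamically coherent, with foliations varying continuously with $g$. For $f,g\in\mathcal U$ there is a homeomorphism $H$ sending center leaves of $f$ to center leaves of $g$, such that $g(H(v))$ and $H(f(v))$ are close inside the same center leaf for every $v$. This distance and $d(H,\mathrm{id})$ are uniformly small if $\mathcal U$ is small \cite{HPS,PSW2}. These are the foliations meant in Theorem \ref{theo.generic}.
\item[(F5)] Accessibility is $C^1$-open \cite{Di} and $C^r$-dense \cite{HHU}.
\item[(F6)] Diffeomorphisms having a periodic point are $C^r$-dense \cite{GS}.
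\end{itemize}

\subsection{Decomposition of measure}

The Rokhlin conditional measures of $m$ on center plaques of two foliation boxes agree, up to a factor, on the overlap \cite{AVW1}. So for almost every $x$ they glue to a Radon measure $\mu_x$ on $\F^c(x)$, defined up to a factor, and $f_*\mu_x$ is proportional to $\mu_{f(x)}$. The foliation $\F^c$ is \textit{absolutely continuous} if almost every $\mu_x$ is absolutely continuous with respect to leaf volume.

The set of $x$ at which $\mu_x$ has infinite derivative with respect to leaf volume is invariant. It carries the singular parts of the measures $\mu_x$, and it has zero volume in each leaf. Hence, for ergodic $f$, the center foliation is either absolutely continuous or singular.

We say that $\{\mu_x\}$ is \textit{$u$-invariant} if the following holds for $m$-almost every $x$ and almost every $x'\in\F^u_\loc(x)$: the unstable holonomy from $\F^c_\loc(x)$ to $\F^c(x')$ sends $\mu_x$ to a multiple of the restriction of $\mu_{x'}$. We define \textit{$s$-invariance} in the same way.

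We say that $\{\nu^u_x\}$ is \textit{$c$-invariant} if, for \emph{every} $x$ and \emph{every} nearby $y\in\F^c(x)$, the center holonomy between the local unstable leaves of $x$ and $y$ sends $\nu^u_x$ to a multiple of the restriction of $\nu^u_y$. Likewise for $\{\nu^s_x\}$.

\subsection{Product boxes}

Let $T^u,T^s,T^c$ be small open discs through one point, in its unstable, stable and center leaves. Inside the center-stable leaf, $\F^s$ and $\F^c$ give a product $P\cong T^s\times T^c$. The foliations $\F^u$ and $\F^{cs}$ then give a \textit{box} $B\cong T^u\times P$, with coordinates $(u,s,c)$. Its plaques are as follows:
\begin{center}
center-stable: $u$ constant; \qquad center-unstable: $s$ constant;\\
center: $(u,s)$ constant; \qquad unstable: $(s,c)$ constant.
\end{center}
By (F3), $c$ is a $C^1$ coordinate on each center plaque. All boxes have diameter much smaller than $r_0$.

For $x=(u,s,c)\in B$, let $\nu_x=\nu_{s,c}$ be the projection to $T^u$ of the restriction of $\nu^u_x$ to the unstable plaque. We normalize it so that a fixed non-negative function in $C_c(T^u)$ has integral one. Then $x\mapsto\nu_x$ is continuous in the vague topology. By (F2) and (F3), the volume of a center-unstable plaque and the measure $m$ are given by
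\begin{equation}\label{eq.fubini}
d\vol^{cu}=A(u,s,c)\,d\nu_{s,c}(u)\,dc,\qquad dm=A'(s,c)\,d\nu_{s,c}(u)\,d\vol_P(s,c),
\end{equation}
with $A,A'$ positive and continuous.

In these terms, $c$-invariance says that in every box $\nu_{s,c}$ does not depend on $c$. The foliation $\F^{cs}$ has continuous Jacobian when, in every sufficiently small box, $\nu_{s,c}=\rho(u,s,c)\,\nu$ for a fixed measure $\nu$ and a positive continuous function $\rho$.

\section{Absolute continuity}\label{sec.invariance}

In this section $f$ is as in Theorem \ref{theo.criterion} and $\F^c$ is absolutely continuous. Passing to the orientation cover of $E^c$, or to $f^2$, we may assume that $f$ preserves an orientation of $E^c$. Accessibility lifts to a connected double cover. Indeed, the at most two classes are permuted by the deck group and have interior points by Baire's theorem, so they are open.

Let $\Phi^t$ be the unit speed flow along $\F^c$. Through $t\mapsto\Phi^t(x)$ we view $\mu_x=\varphi_x(t)\,dt$ as a measure on $\R$, periodic if the leaf is closed. For almost every $x$, the origin is a Lebesgue point of $\varphi_x$ with positive value. We normalize this value to be $1$.

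For an interval $I\ni0$ parametrizing a center arc through $x$, let $I_{-n}\ni 0$ parametrize its image under $f^{-n}$. Put $J_{-n}(x)=\|Df^{-n}|E^c_x\|$. Comparing densities at the origin gives
\begin{equation}\label{eq.scaling}
\mu_{f^{-n}x}(I_{-n})=J_{-n}(x)\,\mu_x(I).
\end{equation}

Call a compact set $K\subset M$ \textit{good} if $x\mapsto\varphi_x\in L^1_\loc(\R)$ is continuous on $K$ and
$$\frac1\delta\int_{-\delta}^\delta|\varphi_x-1|\,dt\longrightarrow0\quad\text{as }\delta\to0,\text{ uniformly for }x\in K.$$
By the theorems of Lusin and Egorov, there are good sets of measure arbitrarily close to one.

\begin{lemma}\label{lemma.uinv}
If $\lambda^c\ge0$, then $\{\mu_x\}$ is $u$-invariant.
\end{lemma}

\begin{proof}
For $x'\in\F^u_\loc(x)$, let $h$ be the unstable holonomy between the center leaves, written in the parameter $t$, so that $h(0)=0$. Let $I\ni0$ be a non-degenerate compact interval on which $h$ is defined. Denote by $D(x,x',I)$ the total variation distance between the normalized restrictions to $I$ of $\mu_x$ and $h^{-1}_*\mu_{x'}$. This quantity is invariant under the dynamics:
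\begin{equation}\label{eq.D}
D(x,x',I)=D(f^{-n}x,f^{-n}x',I_{-n}).
\end{equation}

\textit{Claim.} Let $K$ be good. Suppose that $x_j,x_j'\in K$ lie in the same unstable leaf, at unstable distance tending to zero, and that the intervals $I_j\ni0$ are uniformly bounded. Then $D(x_j,x_j',I_j)\to0$.

We may assume that $x_j\to z\in K$ and that $|I_j|$ converges. By (F3) the holonomies $h_j$ converge to the identity, in the $C^1$ sense on bounded intervals. So both $\varphi_{x_j}$ and $(\varphi_{x_j'}\circ h_j)h_j'$ converge to $\varphi_z$ in $L^1_\loc$. If $\lim|I_j|>0$, then $\mu_z(I_j)$ is bounded away from zero and the claim follows. If $|I_j|\to0$, the average over $I_j$ of the distance from either density to $1$ tends to zero, because $K$ is good. This proves the claim.

\medskip
Take a measurable partition $\xi_0$ into bounded subsets of unstable leaves, such that $f^{-1}\xi_0$ refines $\xi_0$ and $\bigcup_k(f^k\xi_0)(x)=\F^u(x)$ almost everywhere \cite{LS}. Fix $k$ and put $\xi=f^k\xi_0$. It suffices to consider pairs $(x,x')$ where $x$ has law $m$ and $x'$ is drawn from the conditional measure on $\xi(x)$. The law of this pair is symmetric.

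Given $\varepsilon>0$, take a good set with $m(K)>1-\varepsilon^2$, and let
$$K'=\{x\in K:\ m(K\mid f^{-n}\xi)(x)\ge1-\varepsilon\text{ for all }n\ge0\}.$$
Doob's maximal inequality gives $m(K')>1-2\varepsilon$. For almost every $x\in K'$ there are times $n_j\to\infty$ such that
$$x_j:=f^{-n_j}x\in K',\qquad x_j\to x,\qquad\limsup_jJ_{-n_j}(x)\le1 .$$
If $\lambda^c>0$ this is Poincar\'e recurrence. If $\lambda^c=0$ it follows from Atkinson's theorem \cite{At}: for an integrable function of mean zero over an ergodic system, almost every point of a measurable set returns to that set infinitely often with Birkhoff sum as small as prescribed. We apply it to the intersections of $K'$ with the elements of a countable basis.

Suppose that $\mu_x$ gives positive mass to both components of $\R\setminus I$. Choose $R$ with
$$\mu_x([0,R])>\mu_x(I\cap\R_+),\qquad \mu_x([-R,0])>\mu_x(I\cap\R_-).$$
Since $\varphi_{x_j}\to\varphi_x$, equation \eqref{eq.scaling} applied to each half of $I$ shows that $I_{-n_j}\subset[-R,R]$ for large $j$.

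For each $j$ we have $x_j\in K'$, so the set of $x'\in\xi(x)$ with $f^{-n_j}x'\in K$ has conditional measure at least $1-\varepsilon$. The same bound then holds for the set of $x'$ for which this happens infinitely often. For such $x'$ in $\F^u_\loc(x)$, the claim and \eqref{eq.D} give $D(x,x',I)=0$ for all the intervals $I$ just considered.

The exceptional pairs have measure at most $3\varepsilon$, and $\varepsilon$ is arbitrary. So for almost every pair, $\mu_x$ and $h^{-1}_*\mu_{x'}$ are proportional on the interior of the convex hull of $\supp\mu_x$, as far as $h$ is defined. By symmetry, the same is true for the hull of the support of the other measure. Both hulls are neighborhoods of $0$, so the two factors agree. Outside the hulls both measures vanish.
\end{proof}

\begin{lemma}\label{lemma.support}
If $\lambda^c>0$, then for almost every $x$ we have $\varphi_x>0$ almost everywhere on $\R$.
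\end{lemma}

\begin{proof}
By Birkhoff's theorem and continuity of $J^c$, almost every point has a center neighborhood that shrinks exponentially under $f^{-n}$. Since $J^c$ is H\"older, the maps $f^{-n}$ have bounded distortion on it. Take a good set $K$ of positive measure on which the radius $\delta$ of this neighborhood and the distortion bound are uniform.

For almost every $x$ there are $n_j\to\infty$ with $x_j=f^{-n_j}x\in K$. Let $I\ni0$ be any compact interval. By \eqref{eq.scaling}, $\mu_{x_j}(I_{-n_j})\to0$, and so $|I_{-n_j}|\to0$ because $K$ is good. In particular some $I_{-n_j}$ is contained in $(-\delta,\delta)$. Hence all the maps $f^{-n}$ have uniformly bounded distortion on $I$. The proportion of $I_{-n_j}$ on which $\varphi_{x_j}$ vanishes tends to zero. Therefore $\varphi_x$ vanishes only on a null subset of $I$.
\end{proof}

\section{Rigidity}\label{sec.rigidity}

The three lemmas below hold in any center dimension, for $f$ as in (F1)--(F3). We again view $\mu_x$ as a measure on the leaf.

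Fix $r_1\ll r_0$. Let $Z$ be the set of pairs $(x,y)$ at center distance at most $r_1$ such that the center holonomy sends the restriction of $\nu^u_x$ to the open unstable disc of radius $r_1$ around $x$ to a multiple of the restriction of $\nu^u_y$. We take $r_1$ so small that, for finitely many fixed boxes, each of these configurations lies in one box. Holonomies and measures vary continuously, so \textit{$Z$ is closed}. Put $Z_x=\{y:(x,y)\in Z\}$.

\begin{lemma}\label{lemma.Z}
If $\{\mu_x\}$ is $u$-invariant, then for almost every $x$ the set $Z_x$ contains all points of $\supp\mu_x$ at center distance at most $r_1$ from $x$.
\end{lemma}

\begin{proof}
Regard the coordinates $u,s,c$ of a box as random variables for the normalized restriction of $m$. Let $\kappa$ be the conditional law of $c$ given $(u,s)$, and put $\sigma=(s,\kappa)$. Then $\sigma$ is a function of $(u,s)$, and $u$ and $c$ are conditionally independent given $\sigma$.

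By $u$-invariance, $\sigma$ is also almost surely a function of $(s,c)$. So the law of $u$ given $(s,c)$ equals its law given $(\sigma,c)$, which equals its law given $\sigma$. This law is a multiple of $\nu_{s,c}$. Thus $x\mapsto\nu_x$ is almost surely a function of $(u,s)$. In other words, on almost every center plaque it is constant almost everywhere for the conditional measure. Being continuous, it is constant on the support of that measure.
\end{proof}

\begin{lemma}\label{lemma.cinv}
Suppose that $\F^c$ is absolutely continuous and $\{\mu_x\}$ is $u$-invariant. Assume also one of the following:
\begin{itemize}
\item[a)] almost every $\mu_x$ has full support in its leaf;
\item[b)] $f$ is accessible and $\{\mu_x\}$ is $s$-invariant.
\end{itemize}
Then $\{\nu^u_x\}$ is $c$-invariant.
\end{lemma}

\begin{proof}
Case a) follows from Lemma \ref{lemma.Z}, because $Z$ is closed and $m$ has full support.

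In case b), let $G_0$ be the full measure set of points $x\in\supp\mu_x$ for which $\mu_x$ is absolutely continuous and the conclusion of Lemma \ref{lemma.Z} holds. Let $G_{k+1}$ consist of those $x\in G_k$ such that almost every $x'\in\F^u_\loc(x)$ and almost every $x'\in\F^s_\loc(x)$ belongs to $G_k$, with the holonomy sending $\mu_x$ to a multiple of $\mu_{x'}$. By (F2) and the hypotheses, $G=\bigcap_kG_k$ has full measure. From a point of $G$, a dense set of points of each local strong leaf can be reached while staying in $G$ and preserving the measures up to a factor.

Fix $x\in G$ and let $y\in M$ be \emph{arbitrary}. Join $x$ to $y$ by an $su$-path with short legs. Let $h$ be the composition of the holonomies along this path. It is a $C^1$ diffeomorphism from a small center neighborhood $V$ of $x$ onto one of $y$.

Choosing the corners one at a time, we approximate the path by $su$-paths starting at $x$, with all corners in $G$, along which the measures are preserved up to a factor. Let $y_j\to y$ be their endpoints and $h_j\to h$ their holonomies. For $V$ small enough, independently of $j$, we have $h_j(V\cap\supp\mu_x)\subset Z_{y_j}$. Since $Z$ is closed,
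$$h(V\cap\supp\mu_x)\subset Z_y .$$
Hence, for every $y\in M$, the set $Z_y$ has positive leaf volume in every center neighborhood of $y$.

Now take a box of diameter much smaller than $r_1$, and any center plaque in it. Every level set of the continuous map $y\mapsto\nu_y$ on this plaque has positive leaf volume. So the map takes countably many values. Its image is connected and metrizable, hence a single point.
\end{proof}

\begin{lemma}\label{lemma.jacobian}
If $\{\nu^u_x\}$ is $c$-invariant, then $\F^{cs}$ has continuous Jacobian.
\end{lemma}

\begin{proof}
In a box write $\nu_{s,c}=\nu_s$. Fix $s_0$ and a non-zero function $\chi\ge0$ in $C_c(T^c)$, regarded as a function on the center-unstable plaque $\{s=s_0\}$. After shrinking $T^u$ and $T^s$, the stable holonomy maps its support into each plaque $\{s=\text{const}\}$. This holonomy preserves the coordinate $u$.

By (F2), it sends $\chi\vol^{cu}$ to $\tilde\chi\vol^{cu}$, where $\tilde\chi(u,s,c)\ge0$ is continuous, compactly supported in $c$, and non-zero on each center plaque. Projecting both measures to $T^u$ and using \eqref{eq.fubini}, we get
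$$\Big(\int\chi(c)A(u,s_0,c)\,dc\Big)\,d\nu_{s_0}(u)=\Big(\int\tilde\chi(u,s,c)A(u,s,c)\,dc\Big)\,d\nu_s(u).$$
Both factors are positive and continuous in $(u,s)$.
\end{proof}

\subsection{Proof of Theorem \ref{theo.criterion}}

The dichotomy follows from (F1). Suppose that $\F^c$ is absolutely continuous.

If $\lambda^c>0$, Lemmas \ref{lemma.uinv}, \ref{lemma.support} and \ref{lemma.cinv}\,a) show that $\{\nu^u_x\}$ is $c$-invariant. If $\lambda^c<0$, the same argument for $f^{-1}$ shows that $\{\nu^s_x\}$ is $c$-invariant. If $\lambda^c=0$, Lemma \ref{lemma.uinv} applies to both $f$ and $f^{-1}$, and by Lemma \ref{lemma.cinv}\,b) both families are $c$-invariant. Lemma \ref{lemma.jacobian} now gives i), ii) or iii). These conclusions are local, so they descend from the cover used in \S\ref{sec.invariance}.

Conversely, assume i). By \eqref{eq.fubini}, the volume of a center-unstable plaque is equivalent to a product measure in the coordinates $(u,c)$. So a measurable set of zero length in each center leaf has zero volume in each center-unstable leaf. Since $\lambda^c>0$, the local Pesin unstable manifolds are open subsets of center-unstable leaves, and $m$ has absolutely continuous conditional measures on them \cite{BP}. The set is therefore $m$-null. Thus $\F^c$ is not singular, and so it is absolutely continuous. Its conditional measures are equivalent to length by Lemma \ref{lemma.support}. Case ii) is symmetric.

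If both foliations have continuous Jacobian, then \eqref{eq.fubini} and its symmetric version on $P$ give
\begin{equation}\label{eq.triple}
dm=A''(u,s,c)\,d\nu(u)\,d\nu'(s)\,dc
\end{equation}
in small boxes, with fixed measures $\nu,\nu'$ and $A''$ positive and continuous. So the conditional measures on center plaques have positive continuous densities. This covers case iii). \hfill$\Box$

\section{Non-absolute continuity}\label{sec.generic}

Throughout this section $\mathcal U$ is a small neighborhood given by (F4). We show that $c$-invariance implies an identity involving four orbits, and that a $C^r$-small perturbation breaks this identity. Write $\psi_f=\log J^u_f$.

\subsection{An identity on rectangles}

A \textit{rectangle} is a quadruple $(x,y,x',y')$ in a small center-stable plaque, where $x,y$ lie in one center plaque, $x',y'$ lie in another, $x'\in\F^s_\loc(x)$ and $y'\in\F^s_\loc(y)$. We call it \textit{contracting} if the backward iterates of its two center sides stay small and shrink exponentially. For such a rectangle put
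$$Q_f=\sum_{n\in\mathbb Z}\big[\psi_f(f^nx)-\psi_f(f^ny)-\psi_f(f^nx')+\psi_f(f^ny')\big].$$
The terms decay exponentially. To see this, pair the points along the stable sides for $n\ge0$ and along the center sides for $n<0$.

\begin{lemma}\label{lemma.identity}
If $\{\nu^u_x\}$ is $c$-invariant, then $Q_f=0$ for every contracting rectangle.
\end{lemma}

\begin{proof}
For nearby points $v,v'$ of a center-stable leaf, let $R(v,v')$ be the logarithm of the Jacobian at $v$ of the holonomy from $\F^u(v)$ to $\F^u(v')$. By Lemma \ref{lemma.jacobian} it is continuous. It vanishes on the diagonal, it is additive inside a plaque, and it satisfies
$$R(fv,fv')-R(v,v')=\psi_f(v')-\psi_f(v).$$
Iterating backward along center sides and forward along stable sides, we obtain
$$R(x,y)=\sum_{n<0}[\psi_f(f^ny)-\psi_f(f^nx)],\qquad R(x,x')=\sum_{n\ge0}[\psi_f(f^nx)-\psi_f(f^nx')],$$
and similar formulas for $R(x',y')$ and $R(y,y')$. The equality
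$$R(x,y)+R(y,y')=R(x,x')+R(x',y')$$
is then exactly $Q_f=0$.
\end{proof}

\subsection{A rectangle with slow recurrence}

Call a periodic orbit $O$ \textit{center expanding} if its center multiplier has modulus greater than one. Its unstable manifold $W^u(O)$ is then open in a finite union of center-unstable leaves.

\begin{lemma}\label{lemma.rectangle}
Suppose that $f$ is ergodic, that $\{\nu^u_x\}$ is $c$-invariant, and that $O$ is center expanding. There are small discs $D,D'$, open in $W^u(O)\setminus O$, and a contracting rectangle with $x,y\in D$ and $x',y'\in D'$, such that:
\begin{itemize}
\item[i)] the sets $f^n\overline D$ and $f^n\overline{D'}$, $n\in\mathbb Z$, are pairwise disjoint;
\item[ii)] $\liminf_{n\to+\infty}\frac1n\log d(f^nv,y')\ge0$ for each $v\in\{x,y,x',y'\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p\in O$. The short stable plaques through a small local unstable manifold $W$ of $p$ fill a neighborhood $V$ of $p$. Choose $v\in V\setminus W$ with dense forward and backward orbits, and let $x_0\in W$ lie in its stable plaque.

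If $n$ is large and $f^{-n}v\in V$, the stable leaf of $v$ meets $f^nW$ at a point $x_0'$ very close to $v$. Thus $x_0'\ne x_0$, and both points lie in $W^u(O)$ and in one short stable plaque. Their forward orbits are dense, so they are not in $O$. They lie on different orbits: if $x_0'=f^jx_0$ with $j\neq0$, then $x_0$ would be forward asymptotic to a periodic orbit.

The action of $f$ on $W^u(O)\setminus O$, with its intrinsic topology, is free and properly discontinuous. So we can choose small neighborhoods $D\ni x_0$ and $D'\ni x_0'$ that are related by stable holonomy, satisfy i), and have small backward iterates. Any two points $x',y'$ of a center plaque in $D'$ then determine a contracting rectangle.

Fix a small $\varepsilon>0$ and an unstable plaque. We claim that the set of $z$ in this plaque with $d(f^nz,z)\le e^{-\varepsilon n}$ has volume at most $Ce^{-\varepsilon n}$. Cover the $n$-th image of the plaque by unstable balls $U$ of radius $r_0$, with bounded multiplicity. Each $f^{-n}U$ has diameter at most $Ce^{-\varepsilon n}$. So the points $f^nz\in U$ in question lie in a set of diameter at most $Ce^{-\varepsilon n}$. Bounded distortion along unstable leaves gives the claim.

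By Borel--Cantelli, almost every $z$ in every unstable plaque satisfies
$$\liminf_{n\to+\infty}\tfrac1n\log d(f^nz,z)\ge0 .$$
By $c$-invariance and Fubini's theorem, there is a center plaque in $D'$ in which almost every point has this property. Fix any $x'$ in that plaque. The set of $z$ in the plaque with $d(f^nx',z)\le e^{-\varepsilon n}$ has length at most $Ce^{-\varepsilon n}$. Applying Borel--Cantelli again, we find $y'\ne x'$ in the plaque such that ii) holds for $v=x'$ and $v=y'$. It then holds for $x$ and $y$, whose forward orbits approach those of $x'$ and $y'$ exponentially.
\end{proof}

\subsection{The perturbation}

\begin{prop}\label{prop.perturb}
Let $f\in\mathcal U$ be ergodic and have a center expanding periodic orbit. Then every $C^r$-neighborhood of $f$ contains a map whose unstable measures are not $c$-invariant.
\end{prop}

\begin{proof}
Suppose that $c$-invariance holds in a $C^r$-neighborhood of $f$. Choose a finite $k$, with $2\le k\le r$, such that this set contains a $C^k$-neighborhood of $f$ in $\mathrm{Diff}^r_m(M)$. Take the rectangle given by Lemma \ref{lemma.rectangle}.

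\medskip
\textit{Step 1: the map $g$.} Work in a volume preserving chart centered at $y'$. Let $X$ be a smooth, compactly supported, divergence free vector field that is linear near the origin. We require that its linear part preserve $E^s,E^c,E^u$ at $y'$ and have trace $1$ on $E^u$. For small $\eta>0$, let $\theta$ be the time-$\eta^k$ map of the field $\eta X(\cdot/\eta)$, and put $g=f\circ\theta$. Then $\theta$ fixes $y'$, is supported in a ball of radius $O(\eta)$, and converges to the identity in $C^k$ as $\eta\to0$.

By item i) of the lemma, for small $\eta$ the support of $\theta$ misses the closure of
$$\bigcup_{n\le0}f^nD\ \cup\ \bigcup_{n<0}f^nD'.$$
So $D$ and $D'$ lie in the unstable manifold of $O$ for $g$ as well, and they have the same backward iterates under $f$ and $g$.

By items i) and ii), there are integers $N=N(\eta)$ with
\begin{equation}\label{eq.N}
N/\log(1/\eta)\longrightarrow\infty\qquad\text{as }\eta\to0
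\end{equation}
such that, up to time $N$, the orbits of the four corners avoid the support of $\theta$, except for $y'$ at time $0$. The bundle $E^u$ at a point is determined by the derivatives along its backward orbit, and $D\theta(y')$ preserves $E^u(y')$. Hence, for each corner $v$ and all $n\le N$,
\begin{equation}\label{eq.same}
g^nv=f^nv,\qquad \psi_g(g^nv)=\psi_f(f^nv)+
\begin{cases}\eta^k&\text{if }(v,n)=(y',0),\\0&\text{otherwise.}\end{cases}
\end{equation}

Below, $C>0$ and $\omega\in(0,1)$ may change from line to line, but they do not depend on $\eta$.

\medskip
\textit{Step 2: a rectangle for $g$.} Let $H$ be the homeomorphism of (F4). For $0\le n\le N$, let $z_n$ be the point where the local $g$-unstable leaf of $f^nx$ meets the local $g$-center-stable leaf of $H(f^nx)$. We have $g(f^nx)=f^{n+1}x$, and $g(H(f^nx))$ is close to $H(f^{n+1}x)$ in the same center leaf. By uniqueness of local intersections, $g(z_n)=z_{n+1}$. Unstable leaves are uniformly expanded, so $x_g:=z_0$ satisfies $d(x_g,x)\le C\omega^N$.

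Define $y_g$ from $y$ in the same way. For small $\eta$, both $x_g$ and $y_g$ lie in $D$, which is contained in a center-unstable plaque of $g$. They also lie in one center-stable plaque of $g$, namely the one containing the image under $H$ of the center arc from $x$ to $y$. So they lie in one center plaque of $g$.

Let $x_g',y_g'\in D'$ be their images under the stable holonomy of $g$. Then $(x_g,y_g,x_g',y_g')$ is a contracting rectangle for $g$. We claim that
\begin{equation}\label{eq.close}
d(v_g,v)\le C\omega^N\qquad\text{for each of the four corners }v.
\end{equation}
It remains to prove this for $x'$ and $y'$, and the two cases are the same.

By partial hyperbolicity there are positive continuous functions $\alpha<\beta$ on $M$, with $\alpha<1$, having the following property. On a ball of fixed radius around any point $z$, and for all maps close enough to $f$, the derivative has norm at most $\alpha(z)$ on $E^s$ and conorm at least $\beta(z)$ on $E^c\oplus E^u$. We may assume that the rectangle was chosen much smaller than this radius. Let $\alpha_n,\beta_n$ be the products of these functions along $x,\dots,f^{n-1}x$.

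Let $L>1$ be a common Lipschitz constant for the maps and their inverses. For a small fixed $b>0$ and $n\le bN$ we have $d(g^nx_g,f^nx)\le CL^n\omega^N$, which is much smaller than $\alpha_n$. Using the stable leaves of $g$ and of $f$, together with \eqref{eq.same}, we get
$$d(g^nx_g',g^nx')\le d(g^nx_g',g^nx_g)+d(g^nx_g,f^nx)+d(f^nx,f^nx')\le C\alpha_n .$$
All these distances are small. So, by induction, $g^nx_g'$ and $g^nx'$ stay in one local center-unstable leaf of $g$, where their distance is at least $C^{-1}\beta_n\,d(x_g',x')$. Taking $n=\lfloor bN\rfloor$ gives $d(x_g',x')\le C\alpha_n/\beta_n$, which proves \eqref{eq.close}.

\medskip
\textit{Step 3: comparison of the sums.} Let $Q_f$ and $Q_g$ be the sums for the two rectangles. By (F2), the functions $\psi_g$ are uniformly H\"older. The backward iterates of $D$ and $D'$ do not depend on $g$. So the terms of both series are bounded by $C\omega^{|n|}$.

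Choose a small fixed $b'>0$. The terms with $|n|>b'N$ contribute at most $C\omega^N$ to either series. For $|n|\le b'N$, inequality \eqref{eq.close} gives $d(g^nv_g,g^nv)\le C\omega^N$, with a new $\omega<1$. So in these terms we may replace each $v_g$ by $v$, at a total cost of at most $C\omega^N$. By \eqref{eq.same},
$$|Q_g-Q_f-\eta^k|\le C\omega^N .$$
By Lemma \ref{lemma.identity}, $Q_g=Q_f=0$. Thus $\eta^k\le C\omega^N$ for all small $\eta$, which contradicts \eqref{eq.N}.
\end{proof}

\subsection{Proof of Theorem \ref{theo.generic}}

All topological notions here refer to the $C^r$ topology. Let $\mathcal C^u$ and $\mathcal C^s$ be the sets of $g\in\mathcal U$ whose unstable, respectively stable, measures are $c$-invariant. These sets are closed in $\mathcal U$, because the center holonomies and the densities in (F2) vary continuously with $g$.

Let $\mathcal N^+$, $\mathcal N^0$, $\mathcal N^-$ be the sets of accessible $g\in\mathcal U$ whose center foliation is not singular and whose center exponent is positive, zero or negative. The proof of Theorem \ref{theo.criterion} shows that
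$$\mathcal N^+\subset\mathcal C^u,\qquad \mathcal N^-\subset\mathcal C^s,\qquad\mathcal N^0\subset\mathcal C^u\cap\mathcal C^s .$$
By (F5), it is enough to prove that these three sets are nowhere dense. Suppose that one of them is dense in a non-empty open set $\mathcal V$. We may assume that all maps in $\mathcal V$ are accessible, hence ergodic.

If $\mathcal N^+$ is dense in $\mathcal V$, then $\mathcal V\subset\mathcal C^u$. For $f\in\mathcal N^+\cap\mathcal V$, volume is a hyperbolic measure with positive center exponent. By Katok's closing lemma \cite{Ka}, $f$ has a hyperbolic periodic orbit of the same index, which is center expanding. This contradicts Proposition \ref{prop.perturb}. The case of $\mathcal N^-$ follows by taking inverses.

If $\mathcal N^0$ is dense in $\mathcal V$, then $\mathcal V\subset\mathcal C^u\cap\mathcal C^s$. By (F6), some $f\in\mathcal V$ has a periodic point. After a local perturbation as in Step 1, we may assume that its center multiplier does not have modulus one. Proposition \ref{prop.perturb}, applied to $f$ or to $f^{-1}$, gives a contradiction. \hfill$\Box$

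\section{Compact center leaves}\label{sec.compact}

\subsection{Proof of Theorem \ref{theo.compact}}

By (F1), $\F^c$ is absolutely continuous. We normalize the $\mu_x$ to be probabilities, so that $f_*\mu_x=\mu_{f(x)}$. For $x'\in\F^u_\loc(x)$ the unstable holonomy is a $C^1$ diffeomorphism $h:\F^c(x)\to\F^c(x')$. The total variation distance
$$D(x,x')=\|h_*\mu_x-\mu_{x'}\|$$
is invariant under $f$.

Projection in a tubular neighborhood identifies the leaves near a given leaf $L_0$ with $L_0$, by $C^1$ diffeomorphisms that vary continuously. The measures $\mu_x$ then become elements of the separable space $L^1(L_0)$. Cover the space of leaves by finitely many such neighborhoods. By Lusin's theorem, there is a compact set $K$ with $m(K)>1/2$ on which these densities vary continuously. By (F3), $D(x_j,x_j')\to0$ whenever $x_j,x_j'\in K$ and their unstable distance tends to zero.

For almost every $x$ and almost every $x'\in\F^u_\loc(x)$, both backward orbits visit $K$ with frequency greater than $1/2$. So they visit it simultaneously infinitely often, and $D(x,x')=0$. Thus $\{\mu_x\}$ is $u$-invariant and, by symmetry, $s$-invariant.

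By Lemmas \ref{lemma.cinv}\,b) and \ref{lemma.jacobian}, both $\F^{cs}$ and $\F^{cu}$ have continuous Jacobian. Equation \eqref{eq.triple} gives positive continuous densities in boxes. On overlaps they agree up to a factor on almost every plaque, hence on every plaque. They glue along almost every leaf, and by continuity along every leaf. After normalization on the compact leaves they define a positive continuous function on $M$.

Finally, suppose that $\dim E^u=1$. Parametrize $T^u$ by arc length. The coordinate $u$ is constant along center-stable plaques, and it has a continuous non-zero derivative along unstable plaques. So it is a $C^1$ submersion defining $\F^{cs}$. If also $\dim E^s=1$, the same holds for $\F^{cu}$, and the transverse intersection $\F^c$ is a $C^1$ foliation. \hfill$\Box$

\end{document}
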